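\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\s}{\mathfrak s}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Multi-solitons and fast collisions for 1D NLS]{Asymptotic stability of multi-solitons and fast collisions for one dimensional nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

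\begin{document}

\begin{abstract}
We prove that multi-solitons of the nonlinear Schr\"odinger equation on the line are asymptotically stable in $H^1\cap L^{2,1}$, for any number of solitons and any distinct velocities. The nonlinearity may be cubic at the origin: the radiation decays like $t^{-1/2}$ and undergoes modified scattering. Each soliton is assumed to be orbitally stable, with no nonzero eigenvalue and no threshold resonance, which we check for the small solitons of the cubic-quintic equation. The estimates are uniform in the velocities, and this allows us to follow a fast collision from $t=-\infty$ to $t=+\infty$. Moving potentials can also be included. The proof adapts the scheme of Collot and Germain for one soliton. Their weighted norm in distorted Fourier space is replaced by a pseudo-conformal energy, to which each soliton contributes a localized correction.
\end{abstract}

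\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{1D nonlinear Schr\"odinger equations and their multi-solitons}
This article concerns the equation
\begin{equation}\tag{NLS}\label{NLS}
i\partial_t v+\partial_x^2v+g(v)=0,\qquad g(v)=F'(|v|^2)v,\qquad x\in\R,
\end{equation}
whose Hamiltonian is $H(v)=\int[|\partial_xv|^2-F(|v|^2)]\,dx$. The real function $F$ is smooth, with $F(0)=F'(0)=0$. Nothing is required of the cubic coefficient
$$
L=F''(0).
$$
A ground state of frequency $\omega>0$ is a positive even solution $\Phi_\omega\in H^1$ of
$$
\Phi_\omega''-\omega\Phi_\omega+g(\Phi_\omega)=0.
$$
When it exists, it is unique and persists for nearby frequencies. It is smooth in $(\omega,x)$, and all its derivatives decay exponentially in $x$; see \cite{BL}. Each set of parameters $\s=(\omega,p,b,\gamma)$ gives a soliton
\begin{equation}\label{soliton}
R[\s](t,x)=e^{i\theta}\Phi_\omega(x-y),\qquad \theta=px+(\omega-p^2)t+\gamma,\qquad y=2pt+b.
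\end{equation}
We ask whether a solution which is close to a sum of receding solitons resolves into solitons and dispersive radiation.

\subsection{Long range scattering near zero and near one soliton}
When $L\neq0$, small localized solutions decay like linear waves but acquire a logarithmic phase. This is due to Hayashi and Naumkin \cite{HN}, and other proofs are in \cite{KP,IT}. The same behavior occurs in the presence of a static potential \cite{Na,GPR,CP,St}.

Asymptotic stability of one soliton on the whole line goes back to Buslaev and Perelman \cite{BP}, for nonlinearities vanishing to high order. Krieger and Schlag \cite{KS} treated supercritical powers. The long range case was solved by Collot and Germain \cite{CG}, for data in $H^1\cap L^{2,1}$ and in the absence of internal modes and resonances. They mention multi-solitons only as a direction for future work. For the cubic equation, whose soliton has a resonance, see Li and L\"uhrmann \cite{LL}. Convergence on compact sets, for finite energy data, was obtained by Martel \cite{Ma} and Rialland \cite{Ri}.

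\subsection{Stability and collisions of multi-solitons}
Martel and Merle \cite{MM} constructed solutions converging to any sum of stable solitons with distinct velocities. Orbital stability was proved in \cite{MMT} under conditions on the nonlinearity and the relative speeds. Asymptotic stability in dimension three and higher is the subject of \cite{Pe2,RSS}.

On the line, and outside of the integrable case \cite{BJM}, we know of two results describing the solution in the whole space. Perelman \cite{Pe1} considered two solitons with large relative speed, for a nonlinearity which is very flat at the origin. Chen and Moutinho \cite{CM2} considered any number of unstable solitons for $g(v)=|v|^{2k}v$ with $k>\frac{11}4$, on a center-stable manifold, using their theory of charge transfer models \cite{CM1}. In both cases the nonlinearity is far from cubic and the radiation scatters linearly.

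Fast collisions were described by Abou Salem, Fr\"ohlich and Sigal \cite{AFS}, up to times logarithmic in the relative speed. Slow collisions of two equal solitons are studied in \cite{Mo}.

\subsection{Spectrum of the linearized operator}
Linearizing \eqref{NLS} around $e^{i\omega t}\Phi_\omega$ leads to
$$
i\partial_tw=\mathcal L_\omega w,\qquad \mathcal L_\omega w=-w''+\omega w-V_+w-V_-\bar w,
$$
with $V_-=F''(\Phi_\omega^2)\Phi_\omega^2$ and $V_+=F'(\Phi_\omega^2)+V_-$. The vector $(w,\bar w)^\top$ evolves under
$$
\HH_\omega=\sigma_3(-\partial_x^2+\omega)+\mathcal V_\omega,\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
\mathcal V_\omega=\begin{pmatrix}-V_+&-V_-\\V_-&V_+\end{pmatrix}.
$$
Our spectral hypotheses are those of \cite{CG}.

\begin{definition}
A frequency $\omega$ for which $\Phi_\omega$ exists is \emph{admissible} if
\begin{itemize}
\item $c_\omega=\frac d{d\omega}\int\Phi_\omega^2\,dx>0$;
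\item $\HH_\omega$ has no nonzero eigenvalue;
\item $\HH_\omega f=\omega f$ has no nonzero bounded solution.
\end{itemize}
\end{definition}

\subsection{Main results}
Let $\Sigma=H^1\cap L^{2,1}$, where $\|u\|_{L^{2,1}}=\|\la x\ra u\|_2$, and let
$$
J=J(t)=x+2it\partial_x,\qquad \rho(x)=\la x\ra^{-4}.
$$

\begin{theorem}\label{main}
Fix admissible frequencies $\omega_1^0,\dots,\omega_N^0$, constants $B,d>0$, and $\delta\in(0,\frac1{20}]$. There exist $\epsilon_0,c_0,T_0>0$ with the following property. Let $\s_j^0=(\omega_j^0,p_j^0,b_j^0,\gamma_j^0)$ satisfy
$$
|b_j^0|\le B,\qquad D=\min_{j\ne k}|p_j^0-p_k^0|\ge d
$$
(with $D=\infty$ if $N=1$). Let $t_0\ge T_0$, and let $v$ solve \eqref{NLS} with
$$
v(t_0)=\sum_{j=1}^NR[\s_j^0](t_0)+u_0,\qquad u_0\in\Sigma,
$$
where
\begin{equation}\label{eps}
\epsilon:=\|u_0\|_2+\|J(t_0)u_0\|_2+t_0\sum_j\|\rho(\cdot-2p_j^0t_0-b_j^0)u_0\|_2+e^{-c_0Dt_0}<\epsilon_0.
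\end{equation}
Then $v$ exists for all $t\ge t_0$, and the following holds with constants independent of $t_0$ and of the $p_j^0$.
\begin{itemize}
\item[(i)] \emph{Asymptotic stability.} One has $v(t)=\sum_jR[\s_j(t)](t)+u(t)$, with
$$
|\s_j(t)-\s_j^0|+\|u\|_2+t^{1/2}\|u\|_\infty+t^{-\delta}\|Ju\|_2\lesssim\epsilon
$$
and $\|\partial_xu\|_2\lesssim\|\partial_xu_0\|_2+\epsilon\max_j\la p_j^0\ra$. The parameters have limits $\underline\s_j$, and for $t\ge2t_0$,
$$
t|\omega_j-\underline\omega_j|+t|p_j-\underline p_j|+|b_j-\underline b_j|+|\gamma_j-\underline\gamma_j|\lesssim\epsilon^2t^{-\frac12+\delta}.
$$
\item[(ii)] \emph{Modified scattering.} There is a continuous function $W$, with $\|W\|_{L^2\cap L^\infty}\lesssim\epsilon$ and $W(\underline p_j)=0$ for all $j$, such that
$$
u(t,x)=\frac1{\sqrt{2t}}\,W\Big(\frac x{2t}\Big)\exp\Big(\frac{ix^2}{4t}+\frac{iL}2\Big|W\Big(\frac x{2t}\Big)\Big|^2\log t\Big)+\widetilde u(t,x),
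$$
where $\|\widetilde u\|_2\lesssim\epsilon t^{-\frac12+\delta}$ and $\|\widetilde u\|_\infty\lesssim\epsilon t^{-\frac34+\delta}$ for $t\ge2t_0$.
\item[(iii)] \emph{Continuity.} The map $u_0\mapsto(\underline\s_1,\dots,\underline\s_N,W)$ is continuous from $\Sigma$ to $\R^{4N}\times(L^2\cap L^\infty)$.
\end{itemize}
\end{theorem}

The gap $d$ may be arbitrarily small. For $t_0$ large, condition \eqref{eps} holds on a ball of $\Sigma$ centered at the sum of the solitons. For $N=1$ the theorem recovers the asymptotic stability proved in \cite{CG}, with explicit rates. A first consequence concerns the solutions of Martel and Merle.

\begin{corollary}[Stability of pure multi-solitons]\label{pure}
Let the $\s_j^0$ have admissible frequencies and distinct $p_j^0$. Let $\mathcal R\in C([t_1,\infty);H^1)$ solve \eqref{NLS}, with $\|\mathcal R(t)-\sum_jR[\s_j^0](t)\|_{H^1}=O(e^{-ct})$ for some $c>0$. Then $\mathcal R(t_1)\in\Sigma$. For each $\eta>0$, there is a neighborhood of $\mathcal R(t_1)$ in $\Sigma$ such that the solutions issued from it are global forward in time and satisfy (i) and (ii), for some $t_0$, with $\epsilon\le\eta$.
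\end{corollary}

The uniformity in the velocities gives the outcome of a fast collision.

\begin{theorem}[Fast collisions]\label{fast}
Fix $N\ge2$ admissible frequencies and $B\ge1$. Assume that $|b_j^0|\le B$, that $|p_j^0|\le BD$, and that $D$ is large enough. Then \eqref{NLS} has a solution $v\in C(\R;\Sigma)$ such that, with $R=\sum_jR[\s_j^0]$,
$$
\|v(t)-R(t)\|_{H^1}\lesssim e^{-cD|t|}\quad(t\le0),\qquad \|v(t)-R(t)\|_2\lesssim D^{-1}\quad(t\le T_0),
$$
and which satisfies (i) and (ii) with $t_0=T_0$ and $\epsilon\lesssim D^{-1}$. The last conclusion also holds for all solutions whose data at time $0$ are close enough to $v(0)$ in $\Sigma$.
\end{theorem}

Thus exactly $N$ solitons emerge, their parameters have changed by $O(1/D)$, and all that remains is dispersive radiation of size $O(1/D)$. For $N=2$, the symmetries reduce every collision with large relative speed to this setting.

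These statements are unconditional in the following case. The argument is an adaptation of Martel's \cite{Ma}, which we include because both embedded eigenvalues and resonances must be ruled out.

\begin{proposition}\label{cq}
For $g(v)=|v|^2v-|v|^4v$, every sufficiently small $\omega>0$ is admissible.
\end{proposition}

\subsection{Related model: moving potentials}
The proof also applies to
\begin{equation}\label{CT}
i\partial_tv+\partial_x^2v+g(v)=\sum_{j=N+1}^{N+M}\mathsf V_j(x-2p_j^0t-b_j^0)\,v.
\end{equation}
We assume that each $\mathsf V_j$ is real and smooth, with all derivatives exponentially decaying, and that $-\partial_x^2+\mathsf V_j$ has no eigenvalue and no nonzero bounded solution at energy $0$.

\begin{theorem}\label{pot}
Theorem \ref{main}, Corollary \ref{pure} and Theorem \ref{fast} hold for \eqref{CT}, for any $N\ge0$ and $M\ge1$ (with $N+M\ge2$ in Theorem \ref{fast}). The conditions on $p_j^0$ and $b_j^0$, and the sum in \eqref{eps}, now bear on all $N+M$ indices.
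\end{theorem}

For $N=0$, this gives modified scattering for small solutions of the cubic equation with several moving potentials. For $N=M=1$, it describes for all times a fast admissible soliton crossing a defect. Compare the finite time results \cite{HMZ,HM} for the cubic equation.

\subsection{Challenges and ideas of the proof}
We start from the scheme of \cite{CG}. There, the profile $\widetilde f$ of the radiation in distorted Fourier space is kept bounded in $L^\infty$, while $\|\partial_\xi\widetilde f\|_2$ is allowed to grow like $t^\alpha$. Since there is no resonance, $\widetilde f(0)=0$, and this converts the weighted bound into the local decay $t^{-1+\alpha}$. A small further gain is then needed to control the modulation parameters. In the linearization, the frequency is frozen while the phase and position are left free.

We keep this structure. The obstacle is that several moving solitons have no common distorted Fourier transform, so the weighted norm and the further gain have to be obtained differently.

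\medskip\noindent\emph{A weighted norm to which the solitons contribute separately.} For one soliton, the coefficient of $4t^2$ in $\|\partial_\xi\widetilde f\|_2^2$ is the conserved quadratic form of $\sigma_3(\HH-\omega\sgn\HH)$. Because of the spectral gap, this form equals $\|w'\|_2^2+q(w)$ with $q$ \emph{localized}. The operator $J$ is the same in all Galilean frames, so the corrections can be added:
$$
\mathcal E=\|Ju\|_2^2+4t^2\sum_jq_{\omega_j}(w_j),
$$
where $w_j$ is the radiation seen from the $j$th soliton. The vanishing at zero frequency becomes a Hardy inequality. It shows that $\mathcal E$ controls both $\|Ju\|_2^2$ and $t^2\Lambda^2$, where $\Lambda=\sum_j\|\rho w_j\|_2$.

\medskip\noindent\emph{A gain in a parabolic region.} The linear terms contribute $O(\mathcal E^{1/2}\Lambda)$ to $\dot{\mathcal E}$. This is $O(\mathcal E/t)$ with a constant which is not small. To do better, we cut $w_j$ off to the region $t\sim T$, $|x-y_j|\lesssim\sqrt T$, which contains no other soliton. The cutoff errors are controlled by $Ju$, and a resolvent estimate for one soliton shows that $\Lambda$ is $O(t^{-5/4+3\alpha})$ in quadratic mean. This closes all the estimates, and no charge transfer theory is needed.

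\medskip
Several ingredients are borrowed. The pseudo-conformal law is due to Ginibre and Velo \cite{GV}, and versions of $J$ adapted to one scalar potential appear in \cite{CGV,St}. That $\sgn\HH-\sigma_3$ is localized is an observation originating with Buslaev and Perelman; see \cite{BS,Cu}. The pointwise bound uses the wave packets of Ifrim and Tataru \cite{IT}. The incoming solution in Theorem \ref{fast} is built by the high speed argument of \cite{CL,LLT}.

\subsection{Perspectives}
Internal modes, threshold resonances (hence the solitons of the pure cubic equation) and unstable solitons are not covered. Our constants depend on $B$, which measures how far the trajectories are from meeting at one point of space-time. It would be interesting to remove this dependence.

\subsection{Organization of the article}
Sections \ref{secspec} and \ref{seclin} deal with one linearized operator. The equations are derived in Section \ref{seceq} and the bootstrap is set up in Section \ref{secboot}. It is closed in Sections \ref{secmod}, \ref{secweight} and \ref{secpoint}, which treat the local decay and the parameters, the weighted norm, and the pointwise bound. Section \ref{seccons} contains the proofs of Corollary \ref{pure} and Theorems \ref{fast} and \ref{pot}.

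\section{Notations}

Implicit constants depend only on $F$, the $\omega_j^0$, $B$, $d$ and $\delta$. The letter $c$ denotes a positive constant which may decrease from line to line. We write $\|\cdot\|_q$ for the $L^q$ norm, $\la\cdot,\cdot\ra$ for the Hermitian product of $L^2(\R;\mathbb C^2)$, and $\vec w=(w,\bar w)^\top$. We fix a smooth cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

An operator $\mathcal Q$ is \emph{localized} if $\la x\ra^n\mathcal Q\la x\ra^n$ is bounded on $L^2$ and on $H^1$ for every $n$. Continuity or differentiability of a family of localized operators refers to these norms.

The operator $J$ commutes with $i\partial_t+\partial_x^2$. If $h:\mathbb C^n\to\mathbb C$ is smooth and $h(e^{is}\zeta)=e^{is}h(\zeta)$ for real $s$, then
\begin{equation}\label{chain}
iJ\,h(f_1,\dots,f_n)=dh(f_1,\dots,f_n)[iJf_1,\dots,iJf_n].
\end{equation}

\section{The spectrum of the linearized operator}\label{secspec}

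\subsection{General properties}
Set
$$
\Xi_0=i\Phi_\omega,\qquad\Xi_1=\partial_\omega\Phi_\omega,\qquad\Xi_2=-\Phi_\omega',\qquad\Xi_3=ix\Phi_\omega.
$$
The matrix $(\Im\int\Xi_k\overline{\Xi_l})_{k,l}$ is invertible when $c_\omega\ne0$. In that case, let $P_d$ be the projection on the span of the $\vec\Xi_k$ along $\{U:\la U,\sigma_3\vec\Xi_k\ra=0\ \forall k\}$, and let $P_e=1-P_d$. The operator $P_d$ is localized, depends smoothly on $\omega$, and commutes with $\HH_\omega$. Both $\sigma_3P_d$ and $\sigma_3\HH_\omega$ are self-adjoint. We use the following classical facts; see \cite{We1,We2,BP} and \cite[Section 3]{CG}.

\begin{lemma}\label{classical}
Outside of $(-\infty,-\omega]\cup[\omega,\infty)$, the spectrum of $\HH_\omega$ consists of isolated eigenvalues of finite algebraic multiplicity. If $c_\omega>0$, then the range of $P_d$ is the generalized kernel, and
$$
(U,Z)_E=\la\sigma_3\HH_\omega U,Z\ra
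$$
is a scalar product on $X=P_eH^1$, equivalent to that of $H^1$.
\end{lemma}

If $\omega$ is admissible, then $\HH_\omega^{-1}$ is bounded on $X$, and it is symmetric since $(\HH_\omega^{-1}U,Z)_E=\la\sigma_3U,Z\ra$. Hence $\HH_\omega$ is self-adjoint on $X$, with spectrum in $\{|\lambda|\ge\omega\}$. The only dispersive estimate that we need is the following.

\begin{proposition}[Krieger--Schlag {\cite[Proposition 8.1]{KS}}]\label{KSprop}
If $\omega$ is admissible, then
$$
\|\la x\ra^{-1}e^{-it\HH_\omega}P_ef\|_\infty\lesssim|t|^{-3/2}\|\la x\ra f\|_1.
$$
\end{proposition}

\subsection{A concrete example}

\begin{proof}[Proof of Proposition \ref{cq}]
Here $\Phi^2=4\omega/(1+\sqrt{1-16\omega/3}\,\cosh(2\sqrt\omega x))$. Its integral is $\sqrt3\operatorname{artanh}\sqrt{16\omega/3}$, so $c_\omega>0$.

\step{Transformed problem.} A nonzero eigenvalue $\lambda$ is real, since its eigenfunction $f$ lies in $X$ and $0<(f,f)_E=\lambda\la\sigma_3f,f\ra$. The spectrum is symmetric, so we may take $\lambda>0$. Let $f=(h_1+h_2,h_1-h_2)^\top$ be a real eigenfunction, or a real bounded solution with $\lambda=\omega$. Then $L_+h_1=\lambda h_2$ and $L_-h_2=\lambda h_1$, where
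$$
L_+=-\partial_x^2+\omega-3\Phi^2+5\Phi^4,\qquad L_-=-\partial_x^2+\omega-\Phi^2+\Phi^4.
$$
By variation of constants, all derivatives of $f$ of positive order decay exponentially, and so does $f$ if it is an eigenfunction. Let
$$
S=\partial_x-\frac{\Phi'}\Phi,\qquad M_+=-\partial_x^2+\omega-\tfrac13\Phi^4,\qquad M_-=-\partial_x^2+\omega+\Phi^4.
$$
By \cite[Lemma 2]{Ma}, which builds on \cite{CGNT}, $S^2L_+L_-=M_+M_-S^2$. Hence $Y=S^2h_2$ and $Z=\lambda^{-1}M_-Y$ solve
$$
M_-Y=\lambda Z,\qquad M_+Z=\lambda Y.
$$
They are bounded and their derivatives decay exponentially. The function $\omega(Y^2+Z^2)-2\lambda YZ$ also decays exponentially: if $\lambda=\omega$, this follows from $\omega(Z-Y)=-Y''+\Phi^4Y$.

\step{Virial identity.} Let $e=Y'^2+Z'^2-\Phi^4(Y^2-\frac13Z^2)-\omega(Y^2+Z^2)+2\lambda YZ$. The equations give
$$
(xe+YY'+ZZ')'=2(Y'^2+Z'^2)-x(\Phi^4)'(Y^2-\tfrac13Z^2).
$$
Integrate this identity and rescale $x$ by $\sqrt\omega$. With $Q=\omega^{-1/2}\Phi(\cdot/\sqrt\omega)$ and $\mu=-x(Q^4)'\ge0$, we obtain
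\begin{gather*}
2\int(Y'^2+Z'^2)+\omega\int\mu Y^2=\frac\omega3\int\mu Z^2,\\
(-\partial_x^2+1+\lambda/\omega)(Z-Y)=\omega Q^4(Y+\tfrac13Z).
\end{gather*}
Uniformly for small $\omega$, we have $Q^4+\mu\lesssim e^{-2|x|}$, and $\mu\gtrsim1$ on $[1,2]$. Put $n=\|e^{-|x|}Y\|_2$. The second equation gives $\|Z-Y\|_\infty\lesssim\omega(n+\|Z-Y\|_\infty)$, hence $\|Z-Y\|_\infty\lesssim\omega n$. Using $Z^2\le2Y^2+2(Z-Y)^2$ in the first one, we find
$$
\omega n^2\lesssim2\int Y'^2+\frac\omega3\int\mu Y^2\lesssim\omega^3n^2.
$$
So $Y=0$ for small $\omega$. Then $h_2\in\operatorname{Span}(\Phi,x\Phi)$, so that $\lambda^2h_2=L_+L_-h_2=0$ and $f=0$.
\end{proof}

\section{Linear estimates}\label{seclin}

In this section $\omega^0$ is admissible, and all statements are uniform for $\omega$ in a small neighborhood of $\omega^0$.

\subsection{Resolvent bounds and local smoothing}
Proposition \ref{KSprop} gives $\|\rho e^{-it\HH_{\omega^0}}P_e\rho\|_{L^2\to L^2}\lesssim\la t\ra^{-3/2}$. Taking the Laplace transform,
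\begin{equation}\label{LAP}
\sup_{\Im\zeta>0}\|\rho(\HH_{\omega^0}-\zeta)^{-1}P_e\rho\|_{L^2\to L^2}<\infty.
\end{equation}
By continuity, the same bound holds for $\zeta\in(-\omega^0,\omega^0)$. Let $\HH^\flat=\HH_\omega P_e-i\omega P_d$. It can be written $\sigma_3(-\partial_x^2+\omega)+\mathcal V^\flat$ with $\mathcal V^\flat$ localized.

\begin{lemma}\label{res}
For $\Im\zeta>0$, the operator $\HH^\flat-\zeta$ is invertible and
$$
\|\rho(\HH^\flat-\zeta)^{-1}f\|_2\lesssim\|f\|_1+\|f\|_2.
$$
\end{lemma}

\begin{proof}
\underline{Weighted sources.} We first claim that
\begin{equation}\label{LAP2}
\|\rho(\HH^\flat-\zeta)^{-1}\rho\|_{L^2\to L^2}\lesssim1.
\end{equation}
For $\omega=\omega^0$, the resolvent is $(\HH-\zeta)^{-1}P_e-(\zeta+i\omega)^{-1}P_d$, and \eqref{LAP} applies. A dilation by $\sqrt\omega$ turns $\omega^{-1}\HH^\flat$ into $\sigma_3(-\partial_x^2+1)+\rho\,\mathcal U_\omega\rho$, where $\mathcal U_\omega$ is bounded on $L^2$ and norm continuous in $\omega$. Invertibility and \eqref{LAP2} for nearby $\omega$ therefore follow from the resolvent identity and a Neumann series.

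\step{Integrable sources.} For $\Im k>0$, consider the Dirichlet Green function of $-\partial_x^2-k^2$ on $\R\setminus\{0\}$,
$$
\mathsf G_k(x,x')=\frac i{2k}\big(e^{ik|x-x'|}-e^{ik(|x|+|x'|)}\big).
$$
It satisfies $|\mathsf G_k|\le|x|$ and $|\partial_x\mathsf G_k|\le1$. Choose $k_1^2=\zeta-\omega$ and $k_2^2=-\zeta-\omega$ with $\Im k_1,\Im k_2>0$, and let $Z=(\mathsf G_{k_1}f_1,-\mathsf G_{k_2}f_2)^\top$. Then $|Z|\lesssim|x|\|f\|_1$ and $|Z'|\lesssim\|f\|_1$. Moreover $(1-\chi)Z\in H^2$, and
$$
f=(\HH^\flat-\zeta)[(1-\chi)Z]+f^*,\qquad f^*=\chi f-\sigma_3(2\chi'Z'+\chi''Z)-\mathcal V^\flat(1-\chi)Z.
$$
Since $\|\rho Z\|_2+\|\rho^{-1}f^*\|_2\lesssim\|f\|_1+\|f\|_2$, we conclude by \eqref{LAP2}.
\end{proof}

\begin{proposition}[Local smoothing]\label{smoothing}
Let $i\partial_t\Psi=\HH_\omega\Psi+f$ on $[t_1,t_2]$ with $\Psi(t_1)=0$, where $f$ is supported in $|x|\le Y$ for some $Y\ge1$. Then, uniformly in $t_1$ and $t_2$,
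$$
\|\rho\Psi\|_{L^2_tL^2_x}\lesssim Y^{1/2}\|f\|_{L^2_tL^2_x}+\|P_d\Psi\|_{L^2_tL^2_x}.
$$
\end{proposition}

\begin{proof}
Write $i\partial_t\Psi=\HH^\flat\Psi+f+f_d$ with $f_d=(\HH_\omega+i\omega)P_d\Psi$. Extend $f$ and $f_d$ by zero for $t>t_2$, and extend $\Psi$ by this equation. For $\Im\zeta$ large, the Laplace transforms in time satisfy
$$
\rho\widehat\Psi(\zeta)=-\rho(\HH^\flat-\zeta)^{-1}(\widehat f+\widehat f_d)(\zeta).
$$
The right-hand side is holomorphic for $\Im\zeta>0$. By Lemma \ref{res} and the Cauchy--Schwarz inequality, its $L^2$ norm is $\lesssim Y^{1/2}\|\widehat f(\zeta)\|_2+\|\widehat{P_d\Psi}(\zeta)\|_2$. The Paley--Wiener and Plancherel theorems give the result.
\end{proof}

\subsection{A conserved quadratic form}

\begin{lemma}\label{sign}
There is a bounded operator $\mathcal S_\omega$, commuting with $\HH_\omega$ and $P_d$, such that $\sigma_3\mathcal S_\omega$ is self-adjoint and $\mathcal S_\omega-\sigma_3$ is localized and $C^1$ in $\omega$. For $\omega=\omega^0$, it coincides with $\sgn\HH_\omega$ on $X$.
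\end{lemma}

\begin{proof}
Let $\HH^\sharp=\HH_\omega P_e+P_d=\sigma_3(-\partial_x^2+\omega)+\mathcal V^\sharp$, where $\mathcal V^\sharp$ is localized and smooth in $\omega$. For $\tau\in\R$, set
$$
\mathsf R=(\HH^\sharp-i\tau)^{-1},\qquad\mathsf R_0=(\sigma_3(-\partial_x^2+\omega)-i\tau)^{-1}.
$$
For $\omega=\omega^0$, the imaginary axis lies in the resolvent set of $\HH^\sharp$. Using a Neumann series for large $\tau$, we see that $\mathsf R=O(\la\tau\ra^{-1})$ on $L^2$ and $H^1$. This persists for nearby $\omega$, the perturbation being small and bounded. Define, as a strong limit,
$$
\mathcal S_\omega=\frac1\pi\lim_{n\to\infty}\int_{-n}^n\mathsf R\,d\tau.
$$
For real $\lambda\neq0$ we have $\frac1\pi\int_{-n}^n\frac{d\tau}{\lambda-i\tau}=\frac2\pi\arctan\frac n\lambda\to\sgn\lambda$. So the same formula with $\mathsf R_0$ gives $\sigma_3$, and
$$
\mathcal S_\omega-\sigma_3=\frac1\pi\int_\R\big(-\mathsf R_0\mathcal V^\sharp\mathsf R_0+\mathsf R_0\mathcal V^\sharp\mathsf R\mathcal V^\sharp\mathsf R_0\big)\,d\tau.
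$$
The symbol of $\mathsf R_0$ and all its derivatives are $O(\la\tau\ra^{-1})$. Hence $\mathsf R_0=O(\la\tau\ra^{-1})$ on all polynomially weighted $L^2$ and $H^1$ spaces. The integrand and its $\omega$-derivative are thus localized, with norms $O(\la\tau\ra^{-2})$. This proves that the limit exists and that $\mathcal S_\omega-\sigma_3$ is localized and $C^1$.

The commutation relations are inherited from $\mathsf R$. Self-adjointness follows from $(\sigma_3\mathsf R(\tau))^*=\sigma_3\mathsf R(-\tau)$, and the last claim from the spectral theorem in $X$.
\end{proof}

We can now define
$$
\mathcal A_\omega=\sigma_3(\HH_\omega-\omega\mathcal S_\omega)=-\partial_x^2+\mathcal Q_\omega,\qquad\mathcal Q_\omega=\sigma_3\mathcal V_\omega-\omega\sigma_3(\mathcal S_\omega-\sigma_3),
$$
together with the real symmetric bilinear form $q_\omega(w,h)=\frac12\Re\la\mathcal Q_\omega\vec w,\vec h\ra$. We write $q_\omega(w)=q_\omega(w,w)$.

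\begin{proposition}\label{form}
The form $q_\omega$ has the following properties.
\begin{itemize}
\item[(a)] (Localization) $|q_\omega(w,h)|+|\partial_\omega q_\omega(w,h)|\lesssim\|\rho w\|_2\|\rho h\|_2$, and $q_\omega$ is bounded on $H^1\times H^{-1}$.
\item[(b)] (Conservation) If $w\in H^1$ and $\ell=V_+w+V_-\bar w$, then
$$
\Re\int\overline{w'}\,i\ell'\,dx+q_\omega(w,-i\mathcal L_\omega w)=0.
$$
\item[(c)] (Hardy inequality) If $\psi\in H^1_{\rm loc}$ is constant near $+\infty$ and near $-\infty$, then
$$
\|\psi'\|_2^2+q_\omega(\psi)\ge c\big(\|\psi'\|_2^2+\|\rho\psi\|_2^2\big)-C\|P_d\vec\psi\|_2^2.
$$
\end{itemize}
\end{proposition}

\begin{proof}
Item (a) holds because $\mathcal Q_\omega$ is localized and $C^1$ in $\omega$.

\step{Proof of (b).} Let $w$ be Schwartz and $U=\vec w$. The number $\la\sigma_3\HH U,\HH U\ra$ is real. So is $\la\sigma_3\mathcal SU,\HH U\ra$, since it equals
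$$
\la\sigma_3\HH\mathcal SU,U\ra=\la\sigma_3\mathcal S\HH U,U\ra=\la\HH U,\sigma_3\mathcal SU\ra.
$$
Therefore $\Re\la\mathcal AU,-i\HH U\ra=0$, which reads
$$
\Re\int\overline{w'}\,(-i\mathcal Lw)'\,dx+q(w,-i\mathcal Lw)=0.
$$
In the integral, the term $iw''-i\omega w$ of $-i\mathcal Lw$ contributes nothing. This gives (b), which extends to $H^1$ by (a).

\step{Proof of (c) on $X$, for $\omega=\omega^0$.} For $U\in X$,
$$
\la\mathcal AU,U\ra=\big((1-\omega|\HH|^{-1})U,U\big)_E\ge0.
$$
Let $h\in C_c^\infty$ and $Z=P_e\sigma_3\rho h$, and let $\mu_Z$ be the spectral measure of $Z$ in $X$. For $0<\nu<\omega$, the bound \eqref{LAP} gives
$$
\int\frac{2\,d\mu_Z(\lambda)}{\lambda^2-\nu^2}=\sum_\pm\la\sigma_3(\HH\pm\nu)^{-1}Z,Z\ra=\sum_\pm\la\rho(\HH\pm\nu)^{-1}P_e\rho\sigma_3h,h\ra\lesssim\|h\|_2^2.
$$
By monotone convergence, this remains true for $\nu=\omega$. Now $\la\rho U,h\ra=(U,\HH^{-1}Z)_E$, and $\lambda^2(1-\omega/|\lambda|)\ge\frac12(\lambda^2-\omega^2)$ on the spectrum. By the Cauchy--Schwarz inequality,
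$$
|\la\rho U,h\ra|^2\le\la\mathcal AU,U\ra\int\frac{d\mu_Z(\lambda)}{\lambda^2(1-\omega/|\lambda|)}\lesssim\la\mathcal AU,U\ra\|h\|_2^2.
$$
Hence $\|\rho U\|_2^2\lesssim\la\mathcal AU,U\ra$. As $\la\mathcal AU,U\ra\ge\|U'\|_2^2-C\|\rho U\|_2^2$, also $\|U'\|_2^2\lesssim\la\mathcal AU,U\ra$.

\step{The general case.} For $U\in H^1$, we have $\la\mathcal AU,U\ra=\la\mathcal AP_eU,P_eU\ra+O(\|P_dU\|_2^2)$, the cross terms being zero. This proves the inequality for $\psi\in H^1$ and $\omega=\omega^0$. It persists for nearby $\omega$, since $\mathcal Q_\omega$ and $P_d$ are continuous localized families. Finally, if $\psi$ is constant near $\pm\infty$, apply it to $\chi(x/n)\psi$ and let $n\to\infty$. The derivative of the cutoff contributes $O(n^{-1/2})$ in $L^2$.
\end{proof}

\section{Writing the equations}\label{seceq}

\subsection{Decomposition into solitons and radiation}
Given time-dependent parameters $\s_j(t)$, define $\theta_j$ and $y_j$ by \eqref{soliton}, and write
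$$
R_j=R[\s_j(t)](t),\qquad R=\sum_jR_j,\qquad v=R+u,\qquad w_j(t,z)=(e^{-i\theta_j}u)(t,z+y_j).
$$
In the frame of the $j$th soliton, $\Phi$, $\Xi_k$, $V_\pm$ and $P_d$ are evaluated at $\omega_j$. We impose $P_d\vec w_j=0$, that is,
\begin{equation}\label{orth}
\Im\int w_j\overline{\Xi_k}\,dz=0,\qquad 1\le j\le N,\quad0\le k\le3.
\end{equation}
The operator $J$ acts in this frame by
\begin{equation}\label{Jj}
J[e^{i\theta_j}h(x-y_j)]=e^{i\theta_j}(J_jh)(x-y_j),\qquad J_j=z+b_j+2it\partial_z.
\end{equation}
We set $\bar p=\max_j\la p_j^0\ra$.

\begin{lemma}\label{modul}
Let $t$ be large, and assume that $|\s_j^*-\s_j^0|$ and the $L^2$ norm of $u^*=v-\sum_jR[\s_j^*](t)$ are small. Then there are locally unique parameters $\s_j$ for which \eqref{orth} holds, and they depend smoothly on $(t,v)$. With $\eta=\sum_j\|\rho(\cdot-y_j^*)u^*\|_2$, they satisfy
\begin{gather*}
|y_j-y_j^*|\lesssim\eta,\qquad|\s_j-\s_j^*|\lesssim t\eta,\\
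\|u-u^*\|_2+t^{-1}\|J(u-u^*)\|_2+\bar p^{-1}\|\partial_x(u-u^*)\|_2\lesssim\eta.
\end{gather*}
\end{lemma}

\begin{proof}
Drop the index $j$ and let $z=x-y^*$. Then $R[\s]=e^{i\theta^*}e^{i(\beta+\tilde pz)}\Phi_\omega(z-\tilde y)$, where
$$
\tilde p=p-p^*,\qquad\tilde y=b-b^*+2t\tilde p,\qquad\beta=\gamma-\gamma^*+t(\omega-\omega^*)+b^*\tilde p-t\tilde p^2.
$$
Use $(\beta,\omega,\tilde y,\tilde p)$ as unknowns. In these variables, the left-hand sides of \eqref{orth} have derivatives bounded independently of $t$ and $p^*$, and they are $O(\eta)$ at the base point. There, the derivatives of $R[\s]$ are the $e^{i\theta^*}\Xi_k$. So the Jacobian is block diagonal with blocks $-(\Im\int\Xi_l\overline{\Xi_k})$, up to $O(\|u^*\|_2+e^{-cDt})$. The inverse function theorem gives a solution with $|\beta|+|\omega-\omega^*|+|\tilde y|+|\tilde p|\lesssim\eta$, and the estimates follow.
\end{proof}

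Since $v\in C^1(H^{-1})$ and the conditions \eqref{orth} make sense in $H^{-1}$, the parameters are $C^1$ in time.

\subsection{Equations for the radiation}
Set
\begin{equation}\label{mdef}
m_j=(m_j^0,m_j^1,m_j^2,m_j^3)=(\dot\gamma_j+t\dot\omega_j+b_j\dot p_j,\ \dot\omega_j,\ \dot b_j+2t\dot p_j,\ \dot p_j),
\end{equation}
and $\mathcal M_j=-m_j^0-im_j^2\partial_z-m_j^3z$. For any $h(t,z)$,
$$
(i\partial_t+\partial_x^2)[e^{i\theta_j}h(t,x-y_j)]=e^{i\theta_j}[(i\partial_t+\partial_z^2-\omega_j+\mathcal M_j)h](t,x-y_j).
$$
It follows that
\begin{equation}\label{equ}
i\partial_tu+\partial_x^2u+g(u)+G=0,\qquad G=\sum_jG_j+I,
\end{equation}
where, writing $m_j\cdot\Xi=\sum_km_j^k\Xi_k$,
\begin{align*}
G_j&=e^{i\theta_j}(\ell_j+n_j+i\,m_j\cdot\Xi)(x-y_j),\\
\ell_j&=V_+w_j+V_-\bar w_j,\\
n_j&=g(\Phi+w_j)-g(\Phi)-g(w_j)-\ell_j,\\
I&=g(R+u)-g(u)-\sum_j[g(R_j+u)-g(u)].
\end{align*}
In the frame of the $j$th soliton, this becomes
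\begin{equation}\label{eqw}
\partial_tw_j=-i\mathcal L_{\omega_j}w_j+r_j,
\end{equation}
with
$$
r_j=i\mathcal M_jw_j-m_j\cdot\Xi+ig(w_j)+in_j+i\big(e^{-i\theta_j}(G-G_j)\big)(z+y_j).
$$

\begin{lemma}\label{nonlin}
Assume that $|u|\le1$ and that the $\s_j$ are close to the $\s_j^0$. Let $\Pi=\sum_{j\ne k}e^{-c|x-y_j|-c|x-y_k|}$. Then
\begin{gather*}
|n_j|\lesssim e^{-c|z|}|w_j|^2,\qquad|n_j'|\lesssim e^{-c|z|}|w_j|(|w_j|+|w_j'|),\\
|I|\lesssim\Pi,\qquad|JI|\lesssim(\la t\ra+|Ju|)\Pi,\qquad|\partial_xI|\lesssim(\bar p+|\partial_xu|)\Pi.
\end{gather*}
\end{lemma}

\begin{proof}
As a smooth function of $(\Phi,w_j)$, $n_j$ vanishes when $\Phi=0$, and vanishes to second order when $w_j=0$. This gives the first two bounds.

With $R_{<k}=\sum_{j<k}R_j$, we have
$$
I=\sum_k\int_0^1\!\!\int_0^1d^2g(u+sR_{<k}+s'R_k)[R_{<k},R_k]\,ds\,ds'.
$$
So, as a function of $(R_1,\dots,R_N,u)$, both $I$ and its gradient in $u$ are $O(\Pi)$, while its gradient in $R_k$ is $O(\sum_{j\ne k}|R_j|)$. We conclude by \eqref{chain} and the chain rule, using $|JR_k|\lesssim\la t\ra e^{-c|x-y_k|}$ and $|\partial_xR_k|\lesssim\bar p\,e^{-c|x-y_k|}$.
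\end{proof}

\section{The bootstrap argument}\label{secboot}

\subsection{The trapped regime}
We may assume $\epsilon>0$. Let $\alpha=\delta/6$ and $\epsilon_1=C_1\epsilon$. The constants will be chosen in the following order: $C_1$ large, then $T_0$ large, then $\epsilon_0$ small. In particular, $\epsilon_1$ is small and $\epsilon_1^2\le\epsilon$. \emph{Until the bootstrap is closed, implicit constants do not depend on $C_1$.} Define
$$
\Lambda(t)=\sum_j\|\rho w_j\|_2,\qquad K(t)=\epsilon+\|Ju\|_2+t\Lambda,\qquad\Theta(t)=\Big(\frac{\Lambda K}t\Big)^{1/2},
$$
so that $\Lambda\le\Theta\le K/t$.

\begin{definition}
The solution is \emph{trapped} on $[t_0,T_*)$ if it has a decomposition satisfying \eqref{orth}, which starts from the one given by Lemma \ref{modul} with $\s^*=\s^0$, and for which
\begin{equation}\label{trap}
|\s_j-\s_j^0|\le\epsilon_1,\qquad\|u\|_2+t^{1/2}\|u\|_\infty\le\epsilon_1,\qquad K\le\epsilon_1(t/t_0)^\alpha.
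\end{equation}
\end{definition}

At the initial time, Lemma \ref{modul} applies with $\eta\le\epsilon/t_0$. Using also $\|u\|_\infty^2\le t^{-1}\|u\|_2\|Ju\|_2$, we get
\begin{equation}\label{init}
|\s_j-\s_j^0|+\|u\|_2+t^{1/2}\|u\|_\infty+K\lesssim\epsilon\qquad\text{at }t=t_0.
\end{equation}
In the trapped regime, $K\le t$ and $|y_j-y_k|\ge Dt$ for $j\neq k$. Finitely many exponentials $e^{-cDt}$ occur below, with $c$ depending only on $F$ and the $\omega_j^0$. We take $c_0$ to be one quarter of the smallest such $c$. Then, for any fixed $n$,
\begin{equation}\label{expo}
t^ne^{-cDt}\lesssim\epsilon^2t^{-10}.
\end{equation}

\subsection{Bootstrap}

\begin{proposition}\label{boot}
If $v$ is trapped on $[t_0,T_*)$, then \eqref{trap} holds on this interval with $\epsilon_1/2$ in place of $\epsilon_1$.
\end{proposition}

\begin{proof}
By Propositions \ref{param}, \ref{weighted} and \ref{pointwise} below, the three bounds in \eqref{trap} hold with $C(\epsilon+\epsilon_1t_0^{-1/40})$ in place of $\epsilon_1$, where $C$ is independent of $C_1$. It suffices to take $C_1\ge4C$ and $T_0\ge(4C)^{40}$.
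\end{proof}

\subsection{How Proposition \ref{boot} implies Theorem \ref{main}}
By \eqref{init} and continuity, $v$ is trapped on some interval. Let $[t_0,T_*)$ be the maximal one, and suppose that $T_*<\infty$. Then $v$ is bounded in $L^\infty$, so it extends beyond $T_*$ by Appendix \ref{cauchy}. The parameters have limits at $T_*$, by \eqref{mbound} below, and Lemma \ref{modul} extends the decomposition. Proposition \ref{boot} then contradicts maximality. So $v$ is trapped for all times.

Item (i) now follows from \eqref{trap}, Proposition \ref{param} and Lemma \ref{H1}. Items (ii) and (iii) are proved in Section \ref{secscatt}.

\subsection{First consequences of the bootstrap assumption}
From now until the end of Section \ref{secpoint}, $v$ is trapped on $[t_0,T_*)$. We write $|m|=\sum_j|m_j|$.

\begin{lemma}\label{first}
For each $j$,
\begin{gather}
|w_j(z)|\lesssim\la z\ra^{1/2}K/t,\qquad\|\rho w_j'\|_2+\|w_j'\|_{L^2(|z|\le3\sqrt t)}\lesssim K/t,\label{wbound}\\
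\|\rho w_j\|_\infty\lesssim\Theta,\qquad\|I\|_{L^1\cap L^2}+\|JI\|_2\lesssim\epsilon^2t^{-10},\label{Ibound}\\
|m|\lesssim\Lambda^2+\epsilon^2t^{-10}\lesssim K^2/t^2,\label{mbound}\\
\|\rho r_j\|_2\lesssim K^2t^{-2}+Kt^{-5},\qquad\|r_j\|_{L^2(|z|\le3\sqrt t)}\lesssim(K+K^3)t^{-3/2}.\label{rbound}
\end{gather}
\end{lemma}

\begin{proof}
\underline{Proof of \eqref{wbound} and \eqref{Ibound}.} Let
\begin{equation}\label{phi}
\phi_j=e^{-i(z^2+2b_jz)/4t}w_j,\qquad\text{so that}\qquad2t|\phi_j'|=|J_jw_j|.
\end{equation}
Then $\|\phi_j'\|_2\le K/t$ and $\|\phi_j\|_{L^2(-1,1)}\lesssim K/t$, which gives the pointwise bound on $|w_j|=|\phi_j|$. The bounds on $w_j'$ follow from $2t|w_j'|\le|J_jw_j|+|z+b_j||w_j|$. Next, $\|\rho w_j\|_\infty^2\le\|\rho w_j\|_2\|(\rho w_j)'\|_2\lesssim\Lambda K/t$. The bounds on $I$ come from Lemma \ref{nonlin} and \eqref{expo}.

\step{Proof of \eqref{mbound}.} Differentiate \eqref{orth}. The term $-i\mathcal Lw_j$ does not contribute, because $P_d$ commutes with $\HH$. Thus
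$$
\Im\int r_j\overline{\Xi_k}\,dz=-\dot\omega_j\Im\int w_j\partial_\omega\overline{\Xi_k}\,dz.
$$
The right-hand side and the contribution of $\mathcal M_jw_j$ are $O(|m|\Lambda)$. The terms $g(w_j)$ and $n_j$ contribute $O(\Lambda^2)$, and $G-G_j$ contributes $O(e^{-cDt}(1+|m|))$. Inverting the matrix $(\Im\int\Xi_l\overline{\Xi_k})$, we obtain
$$
|m|\lesssim\Lambda^2+|m|\Lambda+e^{-cDt}(1+|m|).
$$
Since $\Lambda\lesssim\epsilon_1$, the terms containing $|m|$ can be absorbed.

\step{Proof of \eqref{rbound}.} By \eqref{wbound} and \eqref{mbound}, $|G_l|\lesssim e^{-c|x-y_l|}K/t$ for each $l$. Hence the last term of $r_j$ is $O(Kt^{-5})$ in both norms. The terms $m_j\cdot\Xi$ and $n_j$ are $O(K^2t^{-2})$ in $L^2$. So are $\rho\mathcal M_jw_j$ and $\rho g(w_j)$, since $|g(w_j)|\lesssim|w_j|^2\lesssim\la z\ra K^2t^{-2}$.

On $|z|\le3\sqrt t$, the $L^2$ norms of $w_j$ and $zw_j$ are $O(Kt^{-1/2})$ and $O(K)$. There, $\mathcal M_jw_j$ is $O(K^3t^{-2})$ in $L^2$, and $g(w_j)$ is $O(\|u\|_\infty^2Kt^{-1/2})=O(Kt^{-3/2})$.
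\end{proof}

\section{Improved local decay and control of the modulation parameters}\label{secmod}

The bound $\Lambda\le K/t$ gives $\|\Lambda\|_{L^2(T,2T)}\lesssim\epsilon_1T^{-1/2+\alpha}$. We now gain almost a quarter of a power of $T$. All time integrals are implicitly restricted to $t<T_*$.

\begin{proposition}\label{gain}
If $T\ge2t_0$, then $\|\Lambda\|_{L^2(T,2T)}\lesssim\epsilon_1T^{-\frac34+3\alpha}$.
\end{proposition}

\begin{proof}
Fix $j$ and drop it from the notation. We work on $[T/2,2T]$, where $K\le\bar K=\epsilon_1(2T)^\alpha$. Freeze the frequency at $\bar\omega=\omega(T/2)$. By \eqref{mbound},
$$
|\omega(t)-\bar\omega|\lesssim\bar K^2/T.
$$
Let $\eta$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$, and set
$$
\psi(t,z)=\eta(t/T)\,\chi(z/\sqrt T)\,w(t,z).
$$
By \eqref{eqw}, $i\partial_t\psi=\mathcal L_{\bar\omega}\psi+f$ and $\psi(T/2)=0$, with
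$$
f=\frac iT\eta'\chi w+\eta\Big(\frac2{\sqrt T}\chi'w'+\frac1T\chi''w\Big)+\eta\chi\big((\mathcal L_\omega-\mathcal L_{\bar\omega})w+ir\big).
$$
This function is supported in $|z|\le2\sqrt T\le3\sqrt t$. On this set, \eqref{wbound} bounds the $L^2$ norms of $w$ and $w'$ by $\bar KT^{-1/2}$ and $\bar KT^{-1}$. The operator $\mathcal L_\omega-\mathcal L_{\bar\omega}$ is a multiplication of size $O(\bar K^2/T)$. Together with \eqref{rbound}, this gives
$$
\|f(t)\|_2\lesssim(\bar K+\bar K^3)T^{-3/2}.
$$
By \eqref{orth} and the decay of the $\Xi_k$, the projection at frequency $\bar\omega$ satisfies
$$
\|P_d\vec\psi\|_2\lesssim(|\omega-\bar\omega|+T^{-1})\Lambda\lesssim(\bar K+\bar K^3)T^{-2}.
$$
Apply Proposition \ref{smoothing} to $\vec\psi$, with source $(f,-\bar f)^\top$ and $Y=2\sqrt T$:
$$
\|\rho\psi\|_{L^2_tL^2_z}\lesssim T^{1/4}\,T^{1/2}\,(\bar K+\bar K^3)T^{-3/2}\lesssim\epsilon_1T^{-\frac34+3\alpha}.
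$$
Finally, for $t\in[T,2T]$, \eqref{wbound} gives $\|\rho(w-\psi)\|_2\lesssim\bar KT^{-5/2}$, which is negligible.
\end{proof}

By H\"older's inequality, for $T\ge2t_0$,
\begin{equation}\label{dyadic}
\int_T^{2T}\Lambda\,dt\lesssim\epsilon_1T^{-\frac14+3\alpha},\qquad\int_T^{2T}(K+K^3)\Theta\,dt\lesssim\epsilon_1^2T^{-\frac18+5\alpha}\le\epsilon_1^2T^{-\frac1{20}}.
\end{equation}

\begin{proposition}\label{param}
We have $|\s_j(t)-\s_j^0|\lesssim\epsilon$. Moreover, for $t\ge2t_0$,
$$
t\int_t^{T_*}(|\dot\omega_j|+|\dot p_j|)\,ds+\int_t^{T_*}(|\dot b_j|+|\dot\gamma_j|)\,ds\lesssim\epsilon_1^2t^{-\frac12+6\alpha}.
$$
\end{proposition}

\begin{proof}
By \eqref{mdef}, $t|\dot\omega_j|+t|\dot p_j|+|\dot b_j|+|\dot\gamma_j|\lesssim t|m|$. The second claim follows from \eqref{mbound} and Proposition \ref{gain}, by summing over dyadic intervals. On $[t_0,2t_0]$, we have $\int t|m|\lesssim\int K^2/t\lesssim\epsilon_1^2$. The first claim follows from \eqref{init}, since $\epsilon_1^2\le\epsilon$.
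\end{proof}

\section{Weighted estimates}\label{secweight}

This section is devoted to the following bound.

\begin{proposition}\label{weighted}
We have $K\lesssim\epsilon$ on $[t_0,2t_0]$, and $K\lesssim(\epsilon+\epsilon_1t_0^{-1/40})(t/t_0)^\alpha$ on $[t_0,T_*)$.
\end{proposition}

The proof uses the modified pseudo-conformal energy
$$
\mathcal E(t)=\|Ju\|_2^2+4t^2\sum_jq_{\omega_j}(w_j).
$$

\subsection{Coercivity}

\begin{lemma}\label{coer}
If $T_0$ is large enough, then $K^2\lesssim\mathcal E+\epsilon^2\lesssim K^2$.
\end{lemma}

\begin{proof}
The upper bound follows from Proposition \ref{form}(a). For the lower bound, let $\psi_j$ be the continuous function which equals $\phi_j$ from \eqref{phi} on $|z|\le dt/2$ and is constant on each side of this interval. The intervals $|x-y_j|<dt/2$ are disjoint, so
$$
\mathcal X:=\|Ju\|_2^2-4t^2\sum_j\|\psi_j'\|_2^2\ge0.
$$
We have $|\psi_j-w_j|\lesssim t^{-1}\la z\ra^2|w_j|$ on $|z|\le dt/2$, and $|\psi_j|+|w_j|\lesssim\la z\ra^{1/2}K/t$ everywhere. Therefore $\|\rho(\psi_j-w_j)\|_2\lesssim Kt^{-2}$. By Proposition \ref{form}(a) and \eqref{orth},
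$$
|q_{\omega_j}(\psi_j)-q_{\omega_j}(w_j)|\lesssim K^2t^{-3},\qquad\|P_d\vec\psi_j\|_2\lesssim Kt^{-2}.
$$
Proposition \ref{form}(c) now gives
\begin{align*}
\mathcal E&\ge\mathcal X+4ct^2\sum_j\big(\|\psi_j'\|_2^2+\|\rho\psi_j\|_2^2\big)-CK^2/t\\
&\ge c'\big(\|Ju\|_2^2+t^2\Lambda^2\big)-C'K^2/t.
\end{align*}
Add $\epsilon^2$, and absorb the last term.
\end{proof}

\subsection{The energy inequality}

\begin{lemma}\label{energy}
There holds $|\dot{\mathcal E}|\lesssim(\epsilon_1^2t^{-1}+t^{-2})K^2+(K+K^3)\Theta$.
\end{lemma}

\begin{proof}
By \eqref{equ}, $Ju$ solves a Schr\"odinger equation with source in $C(L^2)$. Also $w_j\in C(H^1)\cap C^1(H^{-1})$. In view of Proposition \ref{form}(a), we may differentiate:
\begin{align*}
\dot{\mathcal E}&=2\Re\int\overline{Ju}\;iJ\big(g(u)+I\big)\,dx+2\sum_j\Re\int\overline{J_jw_j}\;iJ_j\big(\ell_j+n_j+i\,m_j\cdot\Xi\big)\,dz\\
&\quad+\sum_j\Big[8t^2q_{\omega_j}(w_j,-i\mathcal L_{\omega_j}w_j+r_j)+8t\,q_{\omega_j}(w_j)+4t^2\dot\omega_j(\partial_\omega q)_{\omega_j}(w_j)\Big].
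\end{align*}

\step{The linear terms.} Expanding $J_j=z+b_j+2it\partial_z$, and using the decay of $V_\pm$ and \eqref{wbound},
$$
2\Re\int\overline{J_jw_j}\;iJ_j\ell_j\,dz=8t^2\Re\int\overline{w_j'}\,i\ell_j'\,dz+O\big(t\Lambda(\Lambda+\|\rho w_j'\|_2)\big).
$$
The error is $O(K\Lambda)$. By Proposition \ref{form}(b), the main term cancels exactly with $8t^2q_{\omega_j}(w_j,-i\mathcal L_{\omega_j}w_j)$. Moreover $t|q_{\omega_j}(w_j)|\lesssim t\Lambda^2\le K\Lambda$.

\step{The long range term.} By \eqref{chain}, $|Jg(u)|\lesssim|u|^2|Ju|$. This contributes $O(\epsilon_1^2t^{-1}K^2)$.

\step{The localized nonlinear terms.} By Lemmas \ref{nonlin} and \ref{first},
$$
\|J_jn_j\|_2\lesssim t\|\rho w_j\|_\infty(\|\rho w_j\|_2+\|\rho w_j'\|_2)\lesssim K\Theta,
$$
which contributes $O(K^2\Theta)$. By \eqref{rbound}, $t^2|q_{\omega_j}(w_j,r_j)|\lesssim(K+K^2)\Lambda$.

\step{The modulation and interaction terms.} By \eqref{mbound}, the term $m_j\cdot\Xi$ contributes $O(Kt|m|)=O(K^2\Lambda+K^2t^{-2})$, and the term with $\dot\omega_j$ is $O(K^2\Lambda^2)$. By \eqref{Ibound}, $I$ contributes $O(K^2t^{-2})$.

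The lemma follows, since $\Lambda\le\min(\Theta,1)$ and $K^2\le K+K^3$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Proposition \ref{weighted}]
On $[t_0,2t_0]$, we have $K\le1$ and $\Theta\le K/t$. Lemmas \ref{coer} and \ref{energy} give $|\dot{\mathcal E}|\lesssim(\mathcal E+\epsilon^2)/t$. By Gronwall's lemma and \eqref{init}, $K\lesssim\epsilon$ there.

For $t\ge2t_0$, integrate Lemma \ref{energy} from $2t_0$, using \eqref{trap} and \eqref{dyadic}:
$$
K(t)^2\lesssim\epsilon^2+\alpha^{-1}\epsilon_1^4(t/t_0)^{2\alpha}+\epsilon_1^2t_0^{-1/20}.
$$
As $\epsilon_1^2\le\epsilon$, this is the claim.
\end{proof}

\begin{lemma}\label{H1}
There holds $\|\partial_xu(t)\|_2\lesssim\|\partial_xu_0\|_2+\bar p\,\epsilon_1$.
\end{lemma}

\begin{proof}
Since $G\in C(H^1)$, the energy identity for \eqref{equ} reads
$$
\frac d{dt}H(u)=2\Re\int\overline{\partial_xu}\;i\partial_xG\,dx-2\Re\int\overline{g(u)}\;iG\,dx.
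$$
By Lemmas \ref{nonlin} and \ref{first}, for $c$ small,
$$
\|e^{-c|x-y_j|}\partial_xu\|_2+\|e^{c|x-y_j|}\partial_xG_j\|_2\lesssim\bar pK/t.
$$
With the bounds on $G_j$ and $I$ already obtained, it follows that $|\frac d{dt}H(u)|\lesssim\bar p^2K^2t^{-2}$. The integral of this is $O(\bar p^2\epsilon_1^2)$. Finally $\int|F(|u|^2)|\lesssim\epsilon_1^4$, and Lemma \ref{modul} controls $\partial_xu(t_0)$.
\end{proof}

\section{Pointwise estimate and modified scattering}\label{secpoint}

\subsection{The asymptotic ODE}
Define $a(t,\xi)$ by $u(t,x)=(2t)^{-1/2}e^{ix^2/4t}a(t,x/2t)$. Then $\|a\|_2=\|u\|_2$, $\|\partial_\xi a\|_2=\|Ju\|_2$, and $\|a\|_\infty\lesssim\epsilon_1$. Equation \eqref{equ} becomes
$$
i\partial_ta+\frac1{4t^2}\partial_\xi^2a+F'\Big(\frac{|a|^2}{2t}\Big)a+\Gamma=0,\qquad\Gamma=\sqrt{2t}\,e^{-it\xi^2}G(t,2t\xi).
$$
Fix $\varphi\in C_c^\infty$ with integral $1$, and set $\varphi_t=t^{1/2}\varphi(t^{1/2}\cdot)$ and $A=\varphi_t*a$. In what follows,
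$$
(q,\kappa)=(2,\tfrac12)\quad\text{or}\quad(q,\kappa)=(\infty,\tfrac14).
$$

\begin{lemma}\label{ode}
We have $\|A-a\|_q\lesssim t^{-\kappa}K$, and
$$
i\partial_tA+\frac L{2t}|A|^2A=E,\qquad\|E\|_q\lesssim t^{-1-\kappa}K+t^{\frac14-\kappa}\Lambda.
$$
\end{lemma}

\begin{proof}
The first bound is a case of $\|\varphi_t*h-h\|_q\lesssim t^{-\kappa}\|h'\|_2$. Since $\partial_t\varphi_t=\frac1{2t}\partial_\xi(\xi\varphi_t)$,
\begin{align*}
E&=\Big(\frac i{2t}\xi\varphi_t-\frac1{4t^2}\varphi_t'\Big)*\partial_\xi a+\frac L{2t}\big(|A|^2A-\varphi_t*(|a|^2a)\big)\\
&\qquad-\varphi_t*\Big[\Big(F'\Big(\frac{|a|^2}{2t}\Big)-\frac{L|a|^2}{2t}\Big)a\Big]-\varphi_t*\Gamma.
\end{align*}
The first term is $O(t^{-1-\kappa}K)$ by Young's inequality. So is the second, by comparing both of its parts to $|a|^2a$. The third is $O(\epsilon_1^5t^{-2})=O(Kt^{-2})$. For the last one, Lemma \ref{first} gives
$$
\|\varphi_t*\Gamma\|_q\le\|\varphi_t\|_q\,(2t)^{-1/2}\|G\|_1\lesssim t^{\frac14-\kappa}(\Lambda+\epsilon^2t^{-10}).\qedhere
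$$
\end{proof}

By Proposition \ref{weighted} on the first dyadic interval, and by \eqref{dyadic} on the others,
\begin{equation}\label{Eint}
\int_{t_0}^{2t_0}\|E\|_q\,ds\lesssim\epsilon,\qquad\int_t^{T_*}\|E\|_q\,ds\lesssim\epsilon_1t^{-\kappa+3\alpha}\quad(t\ge2t_0).
\end{equation}

\begin{proposition}\label{pointwise}
There holds $\|u\|_2+t^{1/2}\|u\|_\infty\lesssim\epsilon+\epsilon_1t_0^{-1/5}$.
\end{proposition}

\begin{proof}
The coefficient $L|A|^2/2t$ is real, so $|A(t,\xi)|\le|A(t_0,\xi)|+\int_{t_0}^t|E(s,\xi)|\,ds$. Take the $L^q$ norm, and use \eqref{init}, \eqref{Eint} and the bound on $A-a$.
\end{proof}

\subsection{Modified scattering}\label{secscatt}
The bootstrap is now closed: $T_*=\infty$ and $\epsilon_1\lesssim\epsilon$. By \eqref{Eint}, the function
$$
\widetilde A=A\exp\Big(-\frac{iL}2\int_{t_0}^t|A|^2\frac{ds}s\Big)
$$
converges in $L^q$ to a continuous function $\widetilde A_\infty$, at the rate $\epsilon t^{-\kappa+3\alpha}$. Thus $\||A|^2-|\widetilde A_\infty|^2\|_q\lesssim\epsilon^2t^{-\kappa+3\alpha}$, and
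$$
\vartheta(t)=\frac L2\Big(\int_{t_0}^t|A|^2\frac{ds}s-|\widetilde A_\infty|^2\log t\Big)
$$
converges in $L^q$ at that rate to some $\vartheta_\infty$. With $W=\widetilde A_\infty e^{i\vartheta_\infty}$, we obtain
\begin{equation}\label{alim}
\big\|a(t)-We^{\frac{iL}2|W|^2\log t}\big\|_q\lesssim\epsilon t^{-\kappa+3\alpha},\qquad t\ge2t_0.
\end{equation}
This is the expansion in (ii). Moreover $y_j/2t\to\underline p_j$, and $|a(t,y_j/2t)|=\sqrt{2t}\,|w_j(t,0)|\to0$ by \eqref{wbound}. So $W(\underline p_j)=0$.

For fixed $t$, the parameters $\s_j(t)$ and the function $a(t)\in H^1$ depend continuously on $u_0$, by Appendix \ref{cauchy} and Lemma \ref{modul}. The limits $\s_j(t)\to\underline\s_j$ and $a\,e^{-\frac{iL}2|a|^2\log t}\to W$ in $L^2\cap L^\infty$ are uniform in $u_0$, by Proposition \ref{param} and \eqref{alim}. This proves (iii), and completes the proof of Theorem \ref{main}.

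\section{Pure multi-solitons, collisions and moving potentials}\label{seccons}

In this section, $R_j=R[\s_j^0]$ and $R=\sum_jR_j$ have constant parameters, and $I_0=g(R)-\sum_jg(R_j)$.

\subsection{Proof of Corollary \ref{pure}}
The difference $h=\mathcal R-R$ solves
$$
i\partial_th+\partial_x^2h+F'(|\mathcal R|^2)h=-f,\qquad f=\big(F'(|\mathcal R|^2)-F'(|R|^2)\big)R+I_0.
$$
The norm $\|xf\|_2$ decays exponentially in time. For $\phi_n=\min(|x|,n)$, since $F'$ is real,
$$
\Big|\frac d{dt}\|\phi_nh\|_2\Big|\le2\|\partial_xh\|_2+\|xf\|_2.
$$
Integrate from $t$ to $+\infty$, and then let $n\to\infty$. We find that $h(t)\in\Sigma$ for all $t\ge t_1$, with an exponentially decaying norm. So, for $t_0$ large, $u_0=h(t_0)$ satisfies \eqref{eps} with $\epsilon<\min(\eta,\epsilon_0)$. This condition is open in $\Sigma$, and the flow from $t_1$ to $t_0$ is continuous. Theorem \ref{main} gives the result. \qed

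\subsection{Proof of Theorem \ref{fast}}
Let $T_0$ be given by Theorem \ref{main} with $d=1$. Let $v_n$ be the solution with $v_n(-n)=R(-n)$. Then $u=v_n-R$ solves
$$
i\partial_tu+\partial_x^2u+[g(R+u)-g(R)]+I_0=0.
$$
We measure it with the norm
$$
\|u\|_*=\|u\|_2+\la t\ra^{-1}\|Ju\|_2+D^{-1}\|\partial_xu\|_2.
$$
We have $|JR|\lesssim\la t\ra$ and $|\partial_xR|\lesssim D$. So, by \eqref{chain}, $\|g(R+u)-g(R)\|_*\lesssim\|u\|_*$ as long as $\|u\|_\infty\le1$. Since $|y_j-y_k|\ge2D|t|-2B$, Lemma \ref{nonlin} with $u=0$ gives $\|I_0\|_*\lesssim e^{-cD|t|}$. Therefore, with $C$ independent of $D$ and $n$,
$$
\|u(t)\|_*\le C\int_{-\infty}^te^{C(t-s)}e^{-cD|s|}\,ds.
$$
For $D$ large, this is $O(D^{-1}e^{-cD|t|})$ if $t\le0$, and $O(D^{-1})$ if $0\le t\le T_0$. In particular,
$$
\|u\|_\infty^2\le\|u\|_2\|\partial_xu\|_2\le D\|u\|_*^2\lesssim D^{-1}.
$$
By continuity, $v_n$ exists and satisfies these bounds on $[-n,T_0]$.

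For $n'>n$, the $L^2$ estimate for the difference of two bounded solutions gives
$$
\|v_{n'}(t)-v_n(t)\|_2\lesssim e^{C(t+n)}e^{-cDn}.
$$
So $v_n$ converges, locally uniformly in time, to a solution $v$ on $(-\infty,T_0]$ which obeys the same bounds. By uniqueness, $v\in C(\Sigma)$. At $t_0=T_0$, condition \eqref{eps} holds with $\epsilon\lesssim D^{-1}$, and Theorem \ref{main} applies when $D$ is large. The last assertion follows from the continuity of the flow. \qed

\subsection{Proof of Theorem \ref{pot}}
For $j>N$, we use the constant parameters $\s_j=(1,p_j^0,b_j^0,0)$, and we set
$$
R_j=0,\qquad m_j=0,\qquad n_j=0,\qquad V_+=-\mathsf V_j,\qquad V_-=0,\qquad P_d=0.
$$
No orthogonality condition is imposed for these indices. The operator $\HH=\sigma_3(-\partial_x^2+1+\mathsf V_j)$ has spectrum in $\{|\lambda|\ge1\}$, and $\sigma_3\HH$ is coercive on $H^1$. The estimate of Proposition \ref{KSprop} holds for it, since
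$$
\|\la x\ra^{-1}e^{-it(-\partial_x^2+\mathsf V)}P_{ac}f\|_\infty\lesssim|t|^{-3/2}\|\la x\ra f\|_1
$$
whenever $\la x\ra^4\mathsf V\in L^1$ and zero is not a resonance \cite[Section 3]{Sc}. These were the only inputs of Section \ref{seclin}, whose conclusions thus hold, with $q(w)=\int\mathsf V_j|w|^2$.

Equations \eqref{equ} and \eqref{eqw} are unchanged, except that $I$ contains the additional terms $-\mathsf V_j(x-y_j)R_k$ for $k\le N<j$. These obey the bounds of Lemma \ref{nonlin}. So Sections \ref{secboot}--\ref{secpoint} apply as written.

In the two proofs above, the same terms are added to $I_0$. In the proof of Corollary \ref{pure}, the potentials join the real coefficient $F'(|\mathcal R|^2)$. In the proof of Theorem \ref{fast}, they satisfy $\|\mathsf V_j(\cdot-y_j)u\|_*\lesssim\|u\|_*$. \qed

\appendix
\section{Cauchy theory}\label{cauchy}

We use the following standard facts \cite{GV,Caz}. Since $H^1(\R)\subset L^\infty$, a contraction argument solves \eqref{NLS} and \eqref{CT} locally in $C(\Sigma)\cap C^1(H^{-1})$, with continuous dependence on the data. Solutions are unique in $L^\infty_{\rm loc}(H^1)$. As long as $\|v\|_\infty$ stays bounded, Gronwall's lemma bounds $\|v\|_{H^1}+\|Jv\|_2$ on bounded time intervals, and the solution can be continued.

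\end{document}
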